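\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\HN}{\mathrm{HN}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fS}{\mathfrak{S}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
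\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title{Newton polygons on Ekedahl-Oort strata via Harder-Narasimhan polygons of lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}
Let $x$ be a point, over a finite field $k$, of the good reduction of a Shimura variety of Hodge type. The $p$-torsion at $x$ can be extended to a $p$-divisible group over $k$, which has a Newton polygon. It can also be lifted to a finite flat group scheme over $W(k)$, which has a Harder-Narasimhan polygon in the sense of Fargues. We prove that these two polygons have exactly the same distribution. Hence an Ekedahl-Oort stratum meets a Newton stratum if and only if its points have unramified lifts with the corresponding Harder-Narasimhan polygon, and the proportion of such lifts gives the dimension of the intersection. Over a ramified base we show that the Breuil-Kisin modules of the lifts of $x$ are equidistributed in one of Viehmann's truncations of level one, and we determine all Harder-Narasimhan polygons that occur. The main step compares the two Frobenius endomorphisms of a loop group.

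\section{Introduction}
Throughout, $p$ denotes an odd prime.

\subsection{Ekedahl-Oort and Newton stratifications}
The special fibre $S$ of a Shimura variety of Hodge type with hyperspecial level has two basic stratifications. The Ekedahl-Oort strata $S_w$ record the isomorphism class of the $p$-torsion with its additional structure (\cite{Oort1}, \cite{VW}, \cite{Zhang}). The Newton strata $S_\nu$ record the isogeny class of the $p$-divisible group. A question going back to Oort asks which intersections $S_w\cap S_\nu$ are nonempty, and what their dimensions are.

Oort treated the minimal strata \cite{Oort2}. Harashita \cite{Harashita} and Viehmann \cite{Viehmann} found the generic Newton polygon of each $S_w$. The basic Newton stratum is covered by the criterion of G\"ortz, He and Nie \cite{GHN}. In general, He \cite{He} reduces the question to a recursion in the affine Weyl group. For recent work in the Siegel and unitary cases see \cite{Muller} and \cite{Andrews}. We shall show that the answer is also given, with exact multiplicities, by finite flat group schemes killed by $p$ in mixed characteristic.

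\subsection{Motivations}
Let $G$ be a reductive group over $\Fp$ and $k$ a finite field. Put $\cK=G(k[[u]])$ and $\cK_1=\ker(\cK\to G(k))$. The field $k((u))$ has two Frobenii,
\[
\sigma\Big(\sum a_iu^i\Big)=\sum a_i^pu^i,\qquad \varphi\Big(\sum a_iu^i\Big)=\sum a_i^pu^{pi}.
\]
Viehmann \cite{Viehmann} classified, over $\overline k$, the double cosets $\cK_1g\cK_1$ up to $\sigma$-conjugation by $\cK$. Yan \cite{Yan} linked these truncations of level one directly to Shimura varieties. He lifts a point of $S$ to the Witt vectors and takes the Frobenius of the Breuil-Kisin window of the lift modulo $p$. This element of the loop group is defined up to $\varphi$-conjugation. Since $\sigma$ and $\varphi$ agree on $\cK/\cK_1$, it has a well-defined truncation, and Yan shows that the truncation recovers the Ekedahl-Oort stratum.

Passing to the truncation forgets the lift. Without truncation the two Frobenii give quite different invariants. With respect to $\sigma$, an element $g$ has a Newton point $\nu_\sigma(g)$. With respect to $\varphi$, it has a Harder-Narasimhan point $\nu_\varphi(g)$, studied by Levin and Wang-Erickson \cite{LWE}, who asked how it behaves on moduli spaces of Kisin modules with varying generic fibre. Our starting point is that $\nu_\sigma$ and $\nu_\varphi$ have the same distribution on every double coset $\cK_1g\cK_1$.

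\subsection{Points of a Shimura variety and their lifts}\label{IntroShimura}
Let $\cS$ be the integral canonical model of a Shimura variety of Hodge type, with level $\cG(\Zp)$ at $p$ for a reductive group $\cG$ over $\Zp$, and with sufficiently small level away from $p$. Write $S$ and $G$ for the special fibres, $\cA$ for the universal abelian scheme, and $d=\dim S$. Let $\Lambda^*$ be the representation of $\cG$ corresponding to $H^1(\cA)$, and let $\mu$ be the Hodge cocharacter, normalized to have weights $0$ and $1$ on $\Lambda^*$.

Let $k$ have $q$ elements and let $x\in S(k)$. In a suitable basis the Frobenius at $x$ is $b_x=h\mu(p)$ with $h\in\cG(W(k))$; see Section \ref{Input} for the normalization. Put $\cK_1^W=\ker(\cG(W(k))\to G(k))$. The elements $\kappa b_x$ with $\kappa\in\cK_1^W$ describe the $p$-divisible groups with $\cG$-structure over $k$ whose $p$-torsion is that of $x$. We give $\cK_1^W$ its Haar probability measure, in the spirit of \cite{CEZ}.

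Let $K/\Qp$ be a finite extension with residue field $k$, uniformizer $\pi$ and ramification index $e$. The lifts $\tilde x\in\cS(\cO_K)$ of $x$ carry the probability measure that is uniform modulo each power of $\pi$.

\subsection{Review of Harder-Narasimhan polygons}
Let $H$ be a finite flat commutative group scheme of order $p^r>1$ over $\cO_K$. Its slope is $\mathrm{length}(\omega_H)/er$. Fargues \cite{Fargues} showed that $H$ has a unique filtration by closed flat subgroups whose graded pieces are semistable of decreasing slopes. For $H=\cA_{\tilde x}[p]$ the slopes are the weights on $\Lambda^*$ of a dominant rational cocharacter $\HN(\tilde x)$ of $G$, defined in Section \ref{Deformations}. In the Siegel case $\HN(\tilde x)$ is just the polygon of Fargues.

Earlier comparisons with the Newton polygon concern inequalities, the limit of the polygons of $\cA_{\tilde x}[p^n]$, and Hodge-Newton filtrations; see \cite{Fargues2}, \cite{Shen}, \cite{CPI} and \cite{BM}.

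\subsection{Main results}
\begin{enumerate}[(1)]
\item For every $x\in S(k)$ and every $\nu$ we have (Theorem \ref{Main})
\[
\Prob\{\tilde x\in\cS(W(k))\text{ lifting }x:\ \HN(\tilde x)=\nu\}
=\Prob\{\kappa\in\cK_1^W:\ \nu_\sigma(\kappa b_x)=\nu\}.
\]
\item Let $x$ be any closed point of $S_w$. Then $S_w\cap S_\nu\neq\emptyset$ if and only if $x$ has an unramified lift with $\HN(\tilde x)=\nu$. Over large fields the proportion of such lifts has order $q^{-\delta}$, where $\delta$ is the codimension of $S_w\cap S_\nu$ in $S_w$ (Theorem \ref{OortQuestion}).
\item For arbitrary $K$, the Breuil-Kisin modules modulo $p$ of the lifts of $x$ are equidistributed, up to isomorphism, in one double coset $\cK_1g\cK_1\subset\cK\mu(u^e)\cK$. The cocharacter $e\HN(\tilde x)$ is distributed like the Newton point on this double coset (Proposition \ref{Equidistribution} and Theorem \ref{Main}). As $x$ varies and $k$ grows, its values are exactly the Newton points of the Kottwitz set $B(G,e\mu)$ (Theorem \ref{Mazur}).
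\item For every reductive $G$ over $\Fp$ and every $g\in G(k((u)))$, the functions $\nu_\sigma$ and $\nu_\varphi$ have the same distribution on $\cK_1g\cK_1$ (Theorem \ref{LoopTheorem}). No minuscule hypothesis is needed here.
\end{enumerate}

\begin{remark}\label{IntroRemark}
\begin{enumerate}[(1)]
\item The first result is local, and we prove it for every $\cG$ and every minuscule $\mu$. For $\GL_r$ it has an elementary consequence. Let $(M,F,V)$ be the Dieudonn\'e module of a truncated Barsotti-Tate group $H_0$ of level one over $k$. By Fontaine \cite{Fontaine}, lifts of $H_0$ to $W(k)$ correspond to complements $C$ of $FM$ in $M$. Quotients of the lift correspond to Dieudonn\'e submodules $M'$ with $M'=FM'\oplus(C\cap M')$. So the Newton polygons of the $p$-divisible groups over $k$ with $p$-torsion $H_0$ are exactly the lower convex hulls of the sets
\[
\{(\dim M',\dim (C\cap M')):\ M'=FM'\oplus(C\cap M')\},
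\]
as $C$ varies.
\item The equality is one of distributions. The polygon $\HN(\tilde x)$ can lie strictly on either side of the Newton polygon of $x$ (Example \ref{Example}). We construct no map between the two families of strata, and we do not obtain a closed formula in $w$ for the polygons on $S_w$.
\end{enumerate}
\end{remark}

\subsection{Strategy}
For either Frobenius $\tau$, an element $g$ fixes a canonical flag, of some type $P$, on whose Levi quotient it is semistable. Integrating over the flag reduces the volume of a stratum to an integral on the Levi subgroup. The Jacobian of this reduction is
\[
\det\big(1-\Ad(g)\,d\tau\mid \Lie G/\Lie P\big).
\]
For $\sigma$ it is a unit because the slopes on $\Lie G/\Lie P$ are positive. For $\varphi$ it equals $1$ because $d\varphi=0$. If the integrand is bi-invariant under $\cK_1$, then the rest of the formula involves only the action of $\tau$ on $\cK/\cK_1$, where the two Frobenii agree. So the two distributions satisfy the same recursion. A separate volume computation, combined with the deformation theory of Ito \cite{Ito}, identifies the measure on lifts with the Haar measure on the loop group.

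The recursion follows the pattern of Harder and Narasimhan \cite{HaNa}. For $\sigma$ it is a twisted form of the descent underlying Clozel's compact traces \cite{Clozel}; compare \cite{HeCocenter}. The passage between equal and mixed characteristic uses the matching of double cosets of Kazhdan \cite{Kazhdan}.

\section{Notations and conventions}
\subsection{Groups}
\begin{enumerate}[(1)]
\item The field $k$ is finite with $q$ elements, and $W=W(k)$. The group $\cG$ is reductive over $\Zp$, with connected fibres and special fibre $G$. We fix a Borel subgroup and a maximal torus $T$ in it, both over $\Zp$.
\item We fix a rational inner product $(\ ,\ )$ on $X_*(T)_{\mathbb Q}$ invariant under the Weyl group and under Frobenius. Let $\fa$ be the space of Frobenius invariants and $\fa^+$ its dominant cone.
\item A \textbf{standard parabolic} $P=NM$ is one that is defined over $\Zp$ and contains the \emph{opposite} Borel subgroup. Here $M\supset T$ is the Levi subgroup and $N$ the unipotent radical. Let $N^+$ be opposite to $N$. Let $\fa_M\subset\fa$ consist of the elements central in $M$, and let $\fa_P^+\subset\fa_M$ consist of those that are positive on all roots of $N^+$. Thus $\fa^+=\bigsqcup_P\fa_P^+$.
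\item A cocharacter $\lambda$ is minuscule if its weights on $\Lie G$ lie in $\{-1,0,1\}$. Let $U_\lambda^-$, $Z_\lambda$, $U_\lambda^+$ be the corresponding subgroups. If $R$ is a local ring over which $\lambda$ is defined and $t$ is a nonzerodivisor in its maximal ideal, then inside $\cG(R[1/t])$ we have
\begin{equation}\label{Iwahori}
\cG(R)\cap\lambda(t)\cG(R)\lambda(t)^{-1}=U^+_\lambda(tR)\,Z_\lambda(R)\,U^-_\lambda(R).
\end{equation}
Indeed, a faithful representation shows that an element of the left side lies in $Z_\lambda U_\lambda^-$ modulo $t$, and hence lies in the open cell. The other inclusion is immediate.
\end{enumerate}

\subsection{Kisin modules}
By a \textbf{Kisin module} we mean a finite free $k[[u]]$-module with a $\varphi$-linear endomorphism of its generic fibre whose matrix is invertible. The degree is the $u$-adic valuation of the determinant of that matrix in an integral basis, and the slope is degree divided by rank. The module is semistable if no nonzero saturated stable submodule has smaller slope. Every Kisin module has a unique filtration by saturated stable submodules with semistable quotients of increasing slopes \cite[\S2.3]{LWE}.

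Under Kisin's contravariant classification of finite flat group schemes killed by $p$ over $\cO_K$ \cite[Theorem 2.3.5]{Kisin}, this filtration corresponds to that of Fargues \cite[\S2]{LWE}. With our normalization the slopes are multiplied by $e$.

\section{Loop groups}
\subsection{Frobenii and stable flags}
We treat three pairs $(L,\tau)$ together:
\[
(W[1/p],\sigma),\qquad (k((u)),\sigma),\qquad (k((u)),\varphi).
\]
Let $\cO$ be the ring of integers of $L$, let $\varpi$ be $p$ or $u$, and normalize $\val(\varpi)=1$. Put $\cK=\cG(\cO)$ and $\cK_n=\ker(\cK\to\cG(\cO/\varpi^n))$. For $m\in M(L)$ define $\deg_M(m)\in\fa_M$ by
\[
\langle\chi,\deg_M(m)\rangle=\val\,\chi(m)
\]
for all characters $\chi$ of $M$ defined over $\Zp$.

\begin{definition}
Let $g\in\cG(L)$ and let $P$ be standard. A \textbf{stable flag} of type $P$ is a point $z\in(\cG/P)(L)=\cK/P(\cO)$ with $g\tau(z)=z$. If $z=\kappa P$ with $\kappa\in\cK$, we can write
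\[
\kappa^{-1}g\tau(\kappa)=nm,\qquad n\in N(L),\ m\in M(L).
\]
The \textbf{Levi part} $m$ is well defined up to $\tau$-conjugation by $M(\cO)$, and we put $\deg z=\deg_M(m)$.
\end{definition}

For $Q\supset P$, the image $z_Q$ of $z$ in $\cG/Q$ is stable. Its degree is the orthogonal projection of $\deg z$ to $\fa_{M_Q}$, where $M_Q$ is the Levi subgroup of $Q$.

\begin{definition}
For $\tau=\sigma$, call $g$ \textbf{semistable} if its Newton point is central. For $\tau=\varphi$, call $g$ \textbf{semistable} if it has no stable flag $z$ of type $P\neq\cG$ with $\deg z\in\fa_P^+$. In both cases, a stable flag of type $P$ is \textbf{canonical} if its degree lies in $\fa_P^+$ and its Levi part is semistable in $M$.
\end{definition}

\subsection{Canonical flags for $\sigma$}
\begin{proposition}\label{CanonicalSigma}
For $\tau=\sigma$, every $g\in\cG(L)$ has a unique canonical flag. Its degree is the dominant Newton point $\nu_\sigma(g)$.
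\end{proposition}
\begin{proof}
The slope decomposition gives a rational cocharacter $\nu_g$ over $L$, functorial in the group and compatible with $\sigma$-conjugation, such that $g\sigma(\nu_g)g^{-1}=\nu_g$; see \cite[\S4]{Kottwitz}. Let $P(\nu_g)$ be the parabolic on whose Lie algebra $\nu_g$ has weights $\leq0$. It defines a stable flag.

Let $z=\kappa P$ be any stable flag, with $\kappa^{-1}g\sigma(\kappa)=nm$. Then $\kappa^{-1}\nu_g\kappa=\nu_{nm}$ factors through $P$ and projects to $\nu_m$. It is therefore conjugate to $\nu_m$ under $N$. Hence $\kappa P\kappa^{-1}=P(\nu_g)$ if and only if $P=P(\nu_m)$, that is, if and only if $\nu_m\in\fa_P^+$. A central $\nu_m$ equals $\deg_M(m)$, so this condition says that $z$ is canonical.
\end{proof}

The function $\nu_\sigma$ is locally constant. Indeed, it is determined by the valuations of the eigenvalues of the linear map $(g\sigma)^{[k:\Fp]}$ in finitely many representations.

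\subsection{Canonical flags for $\varphi$}
In this subsection $(L,\tau)=(k((u)),\varphi)$. For a representation $V$ of $G$ over $\Fp$, write $V(g)$ for the Kisin module $(V\otimes\cO,g\varphi)$. The next two statements are a form of the tensor product theorem of \cite{LWE} and \cite{Cornut}. We need them in terms of flags, so we include proofs, by the method of Ramanan and Ramanathan \cite{RR}.

By Lang's theorem we can write $g=y\varphi(y)^{-1}$ with $y\in G(L^{\mathrm{sep}})$. The map $z\mapsto y^{-1}z$ embeds the stable flags of type $P$ in $(G/P)(\Fp)$. In particular there are finitely many stable flags.

\begin{lemma}\label{Tensor}
Let $g$ be semistable and $\nu=\deg_G(g)$. If $\nu$ has a single weight $a$ on $V$, then $V(g)$ is semistable of slope $a$.
\end{lemma}
\begin{proof}
Taking the determinant shows that the slope is $a$. By passing to exterior powers, it suffices to prove the following: if $w\in V\otimes\cO$ is primitive and $g\varphi(w)=\alpha w$, then $\val(\alpha)\geq a$.

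The line through $y^{-1}w$ is fixed by $\varphi$, so it is spanned by some $t\in V$. Write $yt=\beta w$. Since $g\varphi(yt)=yt$, we have $\beta^{p-1}\alpha=1$. Defining the valuation of a vector as the least valuation of a coordinate, we get
\begin{equation}\label{alpha}
\val(\alpha)=(1-p)\val(yt).
\end{equation}

By \cite{Kempf} and \cite[Proposition 1.12]{RR}, there is a rational cocharacter $\lambda$ of $G$ over $\Fp$ with the following properties.
\begin{enumerate}[(a)]
\item The parabolic $P$ on which $\lambda$ has weights $\geq0$ contains the stabilizer in $G(\Fp)$ of the line $\Fp t$.
\item Let $t_0\in V_j$ be the nonzero component of $t$ of lowest $\lambda$-weight, and let $M$ be the centralizer of $\lambda$. There is a homogeneous polynomial $F$ on $V_j$ over $\Fpbar$, of degree $r>0$, with $F(t_0)\neq0$, that transforms under $M$ by the character $r(\lambda,\cdot)$.
\end{enumerate}
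If $t$ is unstable in the sense of invariant theory, then $\lambda$ is a suitable positive multiple of Kempf's optimal cocharacter. Otherwise $\lambda=0$ and $F$ is an invariant polynomial. Letting the central cocharacter $\nu$ act in (b) gives $(\lambda,\nu)=a$. After multiplying $y$ on the right by an element of $G(\Fp)$, we may assume that $P$ is standard and $-\lambda\in\fa_P^+$.

For $s\in\mathrm{Gal}(L^{\mathrm{sep}}/L)$, the element $y^{-1}s(y)$ lies in $G(\Fp)$ and preserves $\Fp t$. By (a), the flag $z=yP$ is defined over $L$, and it is clearly stable. Write $y=\kappa nm$ with $\kappa\in\cK$ and $nm\in P(L^{\mathrm{sep}})$. Then $\deg z=(1-p)\deg_M(m)$. The $V_j$-component of $nmt$ is $mt_0$, so
\[
\val(yt)\leq\val(mt_0)\leq\tfrac1r\val\,F(mt_0)=(\lambda,\deg_M(m)).
\]
By \eqref{alpha} this gives $\val(\alpha)\geq(\lambda,\deg z)$.

Finally, write $\lambda=\lambda_G-\sum_Q\omega_Q$. Here $\lambda_G\in\fa_G$, the sum runs over the maximal proper standard parabolics $Q\supset P$, and $\omega_Q\in\fa_Q^+$ is orthogonal to $\fa_G$. Semistability gives $\deg z_Q\notin\fa_Q^+$, which means $(\omega_Q,\deg z)\leq0$. Therefore $(\lambda,\deg z)\geq(\lambda_G,\nu)=(\lambda,\nu)=a$.
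\end{proof}

\begin{proposition}\label{CanonicalPhi}
Every $g\in G(L)$ has a unique canonical flag. Denote its degree by $\nu_\varphi(g)$. For every $V$, the Harder-Narasimhan slopes of $V(g)$ are the weights of $\nu_\varphi(g)$ on $V$, with the same multiplicities.
\end{proposition}
\begin{proof}
Consider the stable flags, of all types $P$, whose degree lies in $\fa_P^+$. The trivial flag is one of them. Choose one, $z$, for which $\nu=\deg z$ has maximal norm.

Suppose its Levi part is not semistable. Then $z$ is refined by a stable flag $z'$ of type $P'=N'M'\subsetneq P$ and degree $\nu+\delta$, where $\delta\neq0$ is orthogonal to $\fa_M$ and dominant for $M$. Let $\nu'$ be the point of the cone $\fa^+\cap\fa_{M'}$ nearest to $\nu+\delta$. It lies in $\fa_Q^+$ for some $Q\supset P'$. It is then the orthogonal projection of $\nu+\delta$ to $\fa_{M_Q}$, so $\nu'=\deg z'_Q$. The cone contains $\nu+\epsilon\delta$ for small $\epsilon>0$, whence
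\[
|\nu'|^2\geq|\nu+\delta|^2-(1-\epsilon)^2|\delta|^2>|\nu|^2.
\]
This contradicts the choice of $z$. So $z$ is canonical.

Now let $z=\kappa P$ be any canonical flag, with degree $\nu$ and Levi part $m$. Let $V=\bigoplus V_a$ be the weight decomposition for $\nu$. The submodules $\kappa(V_{\leq a}\otimes\cO)$ of $V(g)$ are saturated and stable. Their graded pieces $V_a(m)$ are semistable of slope $a$ by Lemma \ref{Tensor} applied to $M$. So they form the Harder-Narasimhan filtration. For faithful $V$ the stabilizer of this filtration is $\kappa P\kappa^{-1}$, which determines $P$ and $z$.
\end{proof}

\begin{lemma}\label{Contraction}
Let $n\geq1$, and suppose that $\theta=\Ad(g)\circ\varphi$ maps $\cK_j$ into $\cK_{j+1}$ for all $j\geq n$. Then $\kappa\mapsto\kappa g\varphi(\kappa)^{-1}$ is a bijection $\cK_n\to\cK_ng$. In particular $\nu_\varphi$ is locally constant.
\end{lemma}
\begin{proof}
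For $\gamma\in\cK_n$, the unique solution of $\kappa\theta(\kappa)^{-1}=\gamma$ in $\cK_n$ is $\gamma\,\theta(\gamma)\,\theta^2(\gamma)\cdots$. Since $\varphi(\cK_j)\subset\cK_{pj}$, the hypothesis holds for any given $g$ once $n$ is large. The last claim follows because $\nu_\varphi$ is invariant under $\varphi$-conjugation by $\cK$.
\end{proof}

\section{Comparison of polygons}
\subsection{An integration formula}
Let $(L,\tau)$ be any of the three pairs. On the $L$-points of each of $\cG,P,M,N,N^+$ we use the right Haar measure for which the first congruence subgroup has volume $1$. On $P(L)$ this is $dn\,dm$ in the coordinates $nm$. For $\nu\in\fa^+$ put
\[
G^\tau_\nu=\{g\in\cG(L):\nu_\tau(g)=\nu\}.
\]
These sets are open and closed. If $\nu\in\fa_P^+$, then the analogous set $M^\tau_\nu$ consists of the semistable elements of $M(L)$ of degree $\nu$.

Let $\mathcal H(\cG,L)$ be the space of compactly supported functions on $\cG(L)$ that are bi-invariant under $\cK_1$. For each standard $P$, fix representatives of $G(k)/P(k)$ and lift them to elements $\kappa_i\in\cK$. When $L=k((u))$ we take $\kappa_i\in G(k)\subset\cK$. For $f\in\mathcal H(\cG,L)$ define
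\begin{equation}\label{fP}
f_P(m)=\sum_i\int_{N(L)}f\big(\kappa_i\,nm\,\tau(\kappa_i)^{-1}\big)\,dn.
\end{equation}
Then $f_P\in\mathcal H(M,L)$, since $\cK_1$ is normal in $\cK$ and conjugation by $M(\cO)$ preserves $dn$.

\begin{proposition}\label{Integration}
For $f\in\mathcal H(\cG,L)$ and $\nu\in\fa_P^+$ we have
\[
\int_{G^\tau_\nu}f(g)\,dg=\int_{M^\tau_\nu}f_P(m)\,dm.
\]
\end{proposition}
\begin{proof}
Put $N_1^+=N^+(\cO)\cap\cK_1$. Each point of $(\cG/P)(L)$ is uniquely of the form $\kappa_ivP$ with $v\in N_1^+$. By the existence and uniqueness of canonical flags, the maps
\[
\Psi_i:N_1^+\times N(L)M^\tau_\nu\longrightarrow G^\tau_\nu,\qquad (v,y)\longmapsto\kappa_iv\,y\,\tau(\kappa_iv)^{-1},
\]
are injective, and their images partition $G_\nu^\tau$.

These maps are analytic over the subfield $L_0=\Qp$, respectively $\Fp((u))$. Let $\xi\in\Lie N^+$ be a left-invariant tangent vector at $v$, and let $\eta\in\Lie P$ be a right-invariant tangent vector at $y$. In the right-invariant trivialization of the target,
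\[
d\Psi_i(\xi,\eta)=\Ad(\kappa_iv)\big(\xi+\eta-\Ad(y)\,d\tau(\xi)\big).
\]
Our measures correspond to the lattices $\varpi\Lie\cG_\cO=\varpi\Lie N^+_\cO\oplus\varpi\Lie P_\cO$, and $\Ad(\kappa_iv)$ preserves the first of these. So the Jacobian is the absolute value of
\[
\det\nolimits_{L_0}\big(1-\Ad(y)\,d\tau\mid(\Lie\cG/\Lie P)\otimes L\big).
\]
If $\tau=\varphi$, then $d\tau=0$ and the determinant is $1$. If $\tau=\sigma$, then $\Ad(y)\sigma$ makes the quotient an isocrystal whose slopes are the numbers $\langle\alpha,\nu\rangle>0$, for $\alpha$ a root of $N^+$. Its powers therefore tend to zero, and the determinant is a unit.

Thus each $\Psi_i$ preserves measure. Since $v$ and $\tau(v)$ lie in $\cK_1$, the value $f(\Psi_i(v,y))$ does not depend on $v$. The formula follows.
\end{proof}

\subsection{Comparison of the two Frobenii}
\begin{theorem}\label{LoopTheorem}
Let $L=k((u))$. For every $f\in\mathcal H(\cG,L)$ and every $\nu\in\fa^+$,
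\[
\int_{G^\sigma_\nu}f(g)\,dg=\int_{G^\varphi_\nu}f(g)\,dg.
\]
\end{theorem}
\begin{proof}
We use induction on $\dim G$. Suppose first that $\nu\in\fa_P^+$ with $P\neq\cG$. Since $\sigma(\kappa_i)=\varphi(\kappa_i)$, formula \eqref{fP} gives the same function $f_P$ for both Frobenii. The claim follows from Proposition \ref{Integration} and the theorem for $M$.

Now let $\nu\in\fa_G$. For either Frobenius, $\{g:\deg_G(g)=\nu\}$ is the disjoint union of the $G^\tau_{\nu'}$ with $\nu'$ projecting to $\nu$. Only finitely many of these meet the support of $f$. Every such $\nu'\neq\nu$ is noncentral and has just been treated. Subtracting these terms proves the claim. This also covers tori, which start the induction.
\end{proof}

The theorem counts Kisin modules with $G$-structure. Let $\Aut(g)$ be the stabilizer of $g$ for $\varphi$-conjugation by $\cK$.

\begin{corollary}
Let $X\subset G(k((u)))$ be a finite union of $\cK_1$-double cosets that is stable under $\varphi$-conjugation by $\cK$. Summing over the orbits $[g]$ in $X$ with $\nu_\varphi(g)=\nu$, we have
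\[
\sum_{[g]}\frac1{|\Aut(g)|}=\frac{\vol(X\cap G_\nu^\sigma)}{\vol(\cK)}.
\]
\end{corollary}
\begin{proof}
By Lemma \ref{Contraction}, for large $n$ the orbit map of $g$ sends each coset of $\cK_n$ in $\cK$ bijectively onto a coset of $\cK_n$. So $\Aut(g)$ is finite and the orbit has volume $\vol(\cK)/|\Aut(g)|$. Now apply Theorem \ref{LoopTheorem} to the characteristic function of $X$.
\end{proof}

\subsection{Comparison of equal and mixed characteristic}
In this subsection $\tau=\sigma$, and $L$ is $W[1/p]$ or $k((u))$. For $h_1,h_2\in G(k)$ and a minuscule cocharacter $\lambda$ of $T$ defined over $k$, put
\[
D_L(h_1,\lambda,h_2)=\cK_1h_1\lambda(\varpi)h_2\cK_1,
\]
using any lifts of $h_1$ and $h_2$ to $\cK$.

Whether two triples give the same double coset does not depend on $L$. To see this, absorb a Weyl element into $h_1$ and $h_2$ to make $\lambda$ dominant. By the Cartan decomposition, $\lambda$ is then determined by the double coset. By \eqref{Iwahori}, the stabilizer of $D_L(1,\lambda,1)$ in $G(k)\times G(k)$ is
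\[
\{(zv^-,zv^+):z\in Z_\lambda(k),\ v^\pm\in U_\lambda^\pm(k)\}
\]
for both fields. Also $D_L(h_1,\lambda,h_2)$ has volume $q^{\dim U_\lambda^+}$ for both fields.

We say that two functions, one in each space $\mathcal H(\cG,L)$, \textbf{match} if they are supported on double cosets of this form and have the same value on each triple.

\begin{proposition}\label{Mixed}
Matching functions have the same integral over $G^\sigma_\nu$, for every $\nu$.
\end{proposition}
\begin{proof}
Matching functions have the same integral over each fibre of $\deg_G$. So the induction in the proof of Theorem \ref{LoopTheorem} applies once we know that $f\mapsto f_P$ preserves matching. We may assume that $f$ is supported on $\cK\lambda(\varpi)\cK$.

By \eqref{Iwahori}, $\cK\lambda(\varpi)\cK/\cK=G(k)/(Z_\lambda U_\lambda^-)(k)$. The Bruhat decomposition of this set, together with $P(L)\cap\cK=P(\cO)$, gives
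\[
P(L)\cap\cK\lambda(\varpi)\cK=\bigcup_{\lambda'}P(\cO)\lambda'(\varpi)P(\cO),
\]
where $\lambda'$ runs over the Weyl conjugates of $\lambda$ defined over $k$. Hence $f_P$ is supported on the elements $m=m_1\lambda'(\varpi)m_2$ with $m_1,m_2\in M(\cO)$. For such an $m$ the same identity gives
\[
N(L)m\cap\cK\lambda(\varpi)\cK=N(\cO)\,m\,N(\cO).
\]
This set is homogeneous under $N(\cO)\times N(\cO)$, which preserves $dn$. Its volume is $q^{\dim N+r}$, where $r$ is the number of roots $\alpha$ of $N$ with $\langle\alpha,\lambda'\rangle=-1$. Therefore
\[
f_P(m)=q^{r-\dim N}\sum_i\ \sum_{n_1,n_2\in N(k)}f\big(\kappa_in_1m_1\,\lambda'(\varpi)\,m_2n_2\,\sigma(\kappa_i)^{-1}\big).
\]
The right side is expressed through triples alone, so it is the same for both fields.
\end{proof}

\section{Deformations of Breuil-Kisin modules}
\subsection{Universal deformations}\label{Deformations}
From now on $\cK$ and $\cK_1$ refer to $k[[u]]$. Let $\mu$ be a minuscule cocharacter of $T$ over $W$, and put $d=\dim U_\mu^+$. Let $b=h\mu(p)$ with $h\in\cG(W)$, and let $\bar h\in G(k)$ be the reduction of $h$.

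Let $K$ be totally ramified of degree $e$ over $W[1/p]$, with a fixed uniformizer $\pi$. Let $E(u)\in W[u]$ be the minimal polynomial of $\pi$, scaled by a unit so that $E(0)=p$. Then $E\equiv cu^e\pmod p$ with $c\in k^\times$. If $e=1$ we take $\pi=-p$, so that $c=1$. Put $\fS_\infty=W[[u]]$ and $\fS_m=\fS_\infty/u^m$. The Frobenius $\varphi$ of these rings is $\sigma$ on $W$ and sends $u$ to $u^p$.

Since $k$ is finite, Lang's theorem shows that a $\cG$-Breuil-Kisin module of type $\mu$ over $\fS_m$ is given by an element of $\cG(\fS_m)\mu(E)\cG(\fS_m)$, up to $\varphi$-conjugation by $\cG(\fS_m)$. For $1\leq m\leq\infty$ put
\begin{align*}
\Gamma_m&=\ker\big(\cG(\fS_m)\to\cG(W)\big),\\
\Omega_m&=\{g\in\cG(\fS_m)\mu(E)\cG(\fS_m):\ g\equiv b \bmod u\}.
\end{align*}
The isomorphism classes of deformations of $b$ over $\fS_m$ are the orbits of $\Gamma_m$ acting on $\Omega_m$ by $\varphi$-conjugation.

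\begin{theorem}[{Ito \cite[Theorems 1.1.3 and 1.1.7]{Ito}}]\label{ItoTheorem}
The element $b$ has a universal prismatic deformation over $R\cong W[[t_1,\dots,t_d]]$. Write $\mathbb D(A)$ for the set of local $W$-homomorphisms $R\to A$. Evaluation of the universal deformation gives compatible bijections
\[
\mathbb D(\cO_K/\pi^m)\xrightarrow{\ \sim\ }\Omega_m/\Gamma_m,\qquad \mathbb D(\cO_K)\xrightarrow{\ \sim\ }\Omega_\infty/\Gamma_\infty.
\]
\end{theorem}

For $\cG=\GL_r$ and $\mu$ with weights $0$ and $1$, the space $\mathbb D$ is the deformation space of a $p$-divisible group; see \cite[\S1.2]{Ito}. We give $\mathbb D(\cO_K)\cong(\pi\cO_K)^d$ the probability measure that is uniform on each finite set $\mathbb D(\cO_K/\pi^m)$.

\begin{definition}
For $\tilde x\in\mathbb D(\cO_K)$, choose a representative in $\Omega_\infty$ and let $g_{\tilde x}\in G(k((u)))$ be its reduction modulo $p$. It is well defined up to $\varphi$-conjugation by $\cK_1$. Put
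\[
\HN(\tilde x)=\tfrac1e\,\nu_\varphi(g_{\tilde x}).
\]
\end{definition}

\subsection{Equidistribution}
Put $g_0=h\mu(E)$ and
\[
D_{b,K}=\cK_1\,\bar h\mu(cu^e)\,\cK_1\subset G(k((u))).
\]
We give $D_{b,K}$ the normalized Haar measure.

\begin{lemma}\label{EqualMass}
We have $\Omega_m=\Gamma_mg_0\Gamma_m$ for $1\leq m\leq\infty$. For finite $m$, the $\Gamma_m\times\Gamma_m$-invariant probability measure on $\Omega_m$ gives the same mass to all $\varphi$-conjugacy orbits of $\Gamma_m$.
\end{lemma}
\begin{proof}
Let $g=a\mu(E)a'\in\Omega_m$. Then $h^{-1}a(0)\mu(p)a'(0)=\mu(p)$. By \eqref{Iwahori}, the element $h^{-1}a(0)$ lifts to some $s\in U_\mu^+(E\fS_m)Z_\mu(\fS_m)U_\mu^-(\fS_m)$. Then
\[
g=(as^{-1}h^{-1})\cdot g_0\cdot\big(\mu(E)^{-1}s\mu(E)\,a'\big),
\]
and both outer factors lie in $\Gamma_m$. This proves the first claim.

Let $m$ be finite, so that $\fS_m[1/E]=\fS_m[1/p]$. The group
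\[
\mathcal U=\ker\big(\cG(\fS_m[1/p])\to\cG(W[1/p])\big)
\]
consists of the $\Qp$-points of a unipotent group. It is normalized by $g_0$ and contains $\Gamma_m$ as a compact open subgroup. Its Haar measure gives a measure on $\mathcal Ug_0$ that is invariant under $\mathcal U$ on both sides. The set $\Omega_m$ is compact and open in $\mathcal Ug_0$, so the measure in the statement is a multiple of this one.

Let $g\in\Omega_m$. The endomorphism $\theta=\Ad(g)\circ\varphi$ of $\mathcal U$ sends elements congruent to $1$ modulo $u^j$ to elements congruent to $1$ modulo $u^{pj}$. So a power of $\theta$ is trivial. As in Lemma \ref{Contraction}, the map $\gamma\mapsto\gamma\theta(\gamma)^{-1}$ is a bijection of $\mathcal U$. Its Jacobian is $\det(\Ad(\gamma)(1-d\theta))=1$. Hence the orbit $\{\gamma\theta(\gamma)^{-1}g:\gamma\in\Gamma_m\}$ has volume $\vol(\Gamma_m)$, independently of $g$.
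\end{proof}

\begin{proposition}\label{Equidistribution}
Every $g_{\tilde x}$ lies in $D_{b,K}$. If $F$ is a locally constant function on $D_{b,K}$ that is invariant under $\varphi$-conjugation by $\cK_1$, then
\[
\int_{\mathbb D(\cO_K)}F(g_{\tilde x})\,d\tilde x=\int_{D_{b,K}}F(g)\,dg.
\]
\end{proposition}
\begin{proof}
Since $\cG$ is smooth, $\Gamma_\infty$ surjects onto $\cK_1$ and onto each $\Gamma_m$. By Lemma \ref{EqualMass}, the reduction maps $\Omega_\infty\to D_{b,K}$ and $\Omega_\infty\to\Omega_m$ are therefore surjective and respect the invariant probability measures.

We claim that for large $m$ the pullback of $F$ to $\Omega_\infty$ factors through $\Omega_m$. Take a faithful representation in which the weights of $\mu$ lie in $[-a,a]$. If $g,g'\in\Omega_\infty$ have the same image in $\Omega_m$, then the integral matrices $E^ag$ and $E^ag'$ agree modulo $u^m$, because $E$ is a nonzerodivisor in $\fS_m$. Their reductions modulo $p$ then satisfy $\bar g'\bar g^{-1}\in\cK_{m-2ae}$. Since $D_{b,K}$ is compact and $F$ is locally constant, the claim follows.

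The resulting function on $\Omega_m$ is constant on $\Gamma_m$-orbits. By Theorem \ref{ItoTheorem}, the left side of the formula is its unweighted average over these orbits. By Lemma \ref{EqualMass}, so is the right side.
\end{proof}

\subsection{The distribution of Harder-Narasimhan polygons}
\begin{theorem}\label{Local}
For every $\nu\in\fa^+$,
\begin{equation}\label{Ramified}
\Prob\{\tilde x\in\mathbb D(\cO_K):\HN(\tilde x)=\nu\}=\Prob\{g\in D_{b,K}:\nu_\sigma(g)=e\nu\}.
\end{equation}
If $e=1$, this number is also equal to both sides of
\begin{equation}\label{Unramified}
\Prob\{\kappa\in\cK_1^W:\nu_\sigma(\kappa b)=\nu\}=q^{-d}\,\#\{v\in U_\mu^-(k):\nu_\varphi(\bar hv\mu(u))=\nu\}.
\end{equation}
\end{theorem}
\begin{proof}
By Proposition \ref{Equidistribution}, the left side of \eqref{Ramified} is the probability that $\nu_\varphi=e\nu$ on $D_{b,K}$. Theorem \ref{LoopTheorem} lets us replace $\nu_\varphi$ by $\nu_\sigma$.

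Let $e=1$. By Proposition \ref{Mixed}, the distribution of $\nu_\sigma$ on $D_{b,K}$ equals its distribution on $\cK_1^Wb\,\cK_1^W$. The element $\kappa b\kappa'$ is $\sigma$-conjugate to $\sigma^{-1}(\kappa')\kappa b$. This gives the left side of \eqref{Unramified}.

For the right side, the open cell decomposition of $\cK_1$ gives
\[
D_{b,K}=\bigsqcup_{v\in U_\mu^-(k)}\cK_1\,\bar hv\mu(u).
\]
For $g$ in this set and $j\geq1$ we have $\Ad(g)\varphi(\cK_j)\subset\cK_{pj-1}\subset\cK_{j+1}$, because $\mu$ is minuscule and $p\geq3$. By Lemma \ref{Contraction}, $\nu_\varphi$ is constant on each of these $q^d$ cosets.
\end{proof}

Up to the Frobenius pullback relating windows to modules, the elements $\bar hv\mu(u)$ have the shape of the Frobenii of Yan's adapted deformations. By \eqref{Unramified}, these finitely many elements determine the whole distribution of Newton polygons above the given $p$-torsion.

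\begin{example}\label{Example}
We use the notation of Remark \ref{IntroRemark}. Let $M$ have basis
\[
\epsilon,\quad V\epsilon,\quad F\epsilon,\quad F^2\epsilon,\quad F^3\epsilon=V^2\epsilon.
\]
A complement $C$ of $FM$ contains a unique vector of the form $l=V\epsilon+y_1F\epsilon+y_2F^2\epsilon+y_3F^3\epsilon$. A vector with nonzero $\epsilon$-coordinate generates $M$, and $F$ is nilpotent. So the only possible proper nonzero $M'$ with $M'=FM'\oplus(C\cap M')$ is the span of the $F^il$.

If $y_1\neq0$, this span is such a submodule and has slope $1/3$. The polygon then has slopes $\frac13,\frac13,\frac13,\frac12,\frac12$. If $y_1=0$, the span has dimension at most $2$, and the lift is semistable of slope $2/5$. These are thus the two Newton polygons of $p$-divisible groups with this $p$-torsion. Each such group, whichever Newton polygon it has, admits lifts of both kinds.
\end{example}

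\section{Ekedahl-Oort and Newton strata of Shimura varieties}
\subsection{Recall of known results}\label{Input}
We return to the notation of Section \ref{IntroShimura}, with $\mu$ chosen to be dominant in $T$. We use the following three facts.

\begin{enumerate}[(S1)]
\item The $p$-adic completion of $\cS$ carries a prismatic $F$-gauge with $\cG$-structure of type $\mu$. Its restriction to the completed local ring at $x\in S(k)$ is a universal deformation of its fibre at $x$ (\cite[Theorems 2, 4 and 6]{IKY}, \cite[Theorem 1.1.10]{Ito}). We write this fibre as $b_x=h\mu(p)$, so that $\sigma(b_x)$ is the crystalline Frobenius. At a lift $\tilde x$, the representation $\Lambda^*$ gives the contravariant Breuil-Kisin module of $\cA_{\tilde x}[p^\infty]$.

\item Two points of $S(\Fpbar)$ lie in the same Ekedahl-Oort stratum if and only if their double cosets $\cK_1^Wb_x\cK_1^W$, formed over $\Fpbar$, are $\sigma$-conjugate under $\cG(W(\Fpbar))$ (\cite{Viehmann}, \cite[Proposition 6.7]{Wortmann}). The Newton stratum $S_\nu$ is defined by $\nu_\sigma(b_x)=\nu$.

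\item Let $\cG^{(n)}$ be the perfect group scheme with points $\cG(W_n(\Fpbar))$. Let $\mathcal I$ be the group of $\gamma\in\cG(W(\Fpbar))$ for which $\mu(p)\sigma(\gamma)\mu(p)^{-1}$ is integral. It acts on $\cG^{(n)}$ by
\[
h\longmapsto\gamma^{-1}h\,\mu(p)\sigma(\gamma)\mu(p)^{-1}.
\]
For a sufficiently large finite-dimensional quotient $\mathcal I'$ of $\mathcal I$, the rule $x\mapsto h$ defines a morphism $S^{\mathrm{perf}}_{\Fpbar}\to[\cG^{(n)}/\mathcal I']$. It is perfectly smooth of constant relative dimension (\cite[\S7.2]{XZ}, \cite[\S4.4]{SYZ}). It is surjective by \cite{KMS} and \cite[Proposition 1.4.4]{KisinModp}. For large $n$ the point $\nu_\sigma(h\mu(p))$ depends only on $h$ modulo $p^n$, and its level sets in $\cG^{(n)}$ are locally closed (\cite{Vasiu}, \cite{RaRi}).
\end{enumerate}

By (S1), the lifts of $x$ to $\cO_K$ form the set $\mathbb D(\cO_K)$ for $b=b_x$. By Proposition \ref{CanonicalPhi}, the weights of $\HN(\tilde x)$ on $\Lambda^*$ are the slopes of $\cA_{\tilde x}[p]$ in the sense of Fargues. Theorem \ref{Local} now reads as follows.

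\begin{theorem}\label{Main}
Let $x\in S(k)$, and let $K$ have residue field $k$ and ramification index $e$. On the lifts of $x$ to $\cO_K$, the function $e\HN$ has the same distribution as $\nu_\sigma$ on $D_{b_x,K}$. If $e=1$, this is the distribution of $\nu_\sigma(\kappa b_x)$ for $\kappa\in\cK_1^W$. \qed
\end{theorem}

\subsection{Intersections of strata}
An \textbf{unramified lift} of $x\in S(\Fpbar)$ is a lift to $W(k)$, for some finite field $k$ over which $x$ is defined.

\begin{theorem}\label{OortQuestion}
Let $x\in S_w(\Fpbar)$ and $\nu\in\fa^+$. Then $S_w\cap S_\nu\neq\emptyset$ if and only if $x$ has an unramified lift with $\HN(\tilde x)=\nu$. In that case put $\delta=\dim S_w-\dim(S_w\cap S_\nu)$. There are a finite field $k_1$ and an integer $a\geq1$ such that, as $k$ runs over the finite extensions of $k_1$,
\[
\Prob\{\tilde x\in\cS(W(k))\text{ lifting }x:\HN(\tilde x)=\nu\}=\big(a+O(q^{-1/2})\big)q^{-\delta}.
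\]
\end{theorem}
\begin{proof}
Take $n$ large, and let $Y_w$ and $Y_\nu$ be the subsets of $\cG^{(n)}$ defined by the two conditions in (S2). By (S3), $S_w\cap S_\nu$ is nonempty if and only if $Y_w\cap Y_\nu$ is, and then $\delta=\dim Y_w-\dim(Y_w\cap Y_\nu)$.

Write $b_x=h\mu(p)$ over a finite field. Every element of $\cK_1^Wb_x\cK_1^W$ is $\sigma$-conjugate under $\cK_1^W$ to an element of $\cK_1^Wb_x$. So $Y_w$ is the preimage of the $\mathcal I$-orbit of $\bar h$ under $\cG^{(n)}\to\cG^{(1)}$. The set $Y_\nu$ is stable under $\mathcal I$. Hence all fibres of $Y_w\cap Y_\nu$ over this orbit are isomorphic to
\[
Z=\{\kappa\in\ker(\cG^{(n)}\to\cG^{(1)}):\ \nu_\sigma(\kappa b_x)=\nu\}.
\]
Thus $Z$ is nonempty exactly when $S_w\cap S_\nu$ is, and it then has codimension $\delta$ in the kernel.

By Theorem \ref{Main}, the probability in the statement equals $\#Z(k)/q^{(n-1)\dim G}$. Since $\HN$ is locally constant on the set of lifts, this probability is positive exactly when some lift has polygon $\nu$. This proves the equivalence. The estimate is the Lang-Weil theorem for $Z$, with $k_1$ a field of definition of its irreducible components.
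\end{proof}

\begin{corollary}
The set of pairs $(\nu_\sigma(b_x),\HN(\tilde x))$, for $x\in S(\Fpbar)$ and $\tilde x$ an unramified lift, is invariant under exchanging the two entries.
\end{corollary}
\begin{proof}
By Theorem \ref{OortQuestion}, the pair $(\nu,\nu')$ occurs if and only if some Ekedahl-Oort stratum meets both $S_\nu$ and $S_{\nu'}$.
\end{proof}

\begin{corollary}
Let $A$ be a principally polarized abelian scheme over $W(k)$ whose mod $p$ Galois representation is irreducible. Then $A_{\Fpbar}[p]$ is isomorphic to the $p$-torsion of a supersingular principally polarized abelian variety.
\end{corollary}
\begin{proof}
The group $A[p]$ has no proper nonzero closed flat subgroup, so it is semistable. It stays semistable after enlarging $k$, because the Harder-Narasimhan filtration is unique and therefore descends. After adding a level structure we apply Theorem \ref{OortQuestion} to the Siegel variety, with $\nu$ of constant slope $1/2$.
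\end{proof}

\subsection{Polygons over ramified fields}
Recall that the Newton points of the elements of $G(\Fpbar[[u]])\,\lambda(u)\,G(\Fpbar[[u]])$ are exactly those of the finite Kottwitz set $B(G,\lambda)$. This is Mazur's inequality together with its converse (\cite{RaRi}, \cite{Gashi}).

\begin{theorem}\label{Mazur}
Let $K$ be a finite extension of the local reflex field, with ramification index $e$ over $\Qp$. As $K'$ runs over the finite unramified extensions of $K$, the values of $e\HN$ on the sets $\cS(\cO_{K'})$ are exactly the Newton points of $B(G,e\mu)$.
\end{theorem}
\begin{proof}
We use the same uniformizer, and hence the same constant $c$, for all $K'$. Every value occurs with positive probability. By Theorem \ref{Main} it is then a Newton point on some $D_{b_x,K'}\subset\cK\mu(u^e)\cK$, and so it belongs to $B(G,e\mu)$.

Conversely, let $\nu$ be a Newton point of $B(G,e\mu)$. After $\sigma$-conjugation, it is the Newton point of $g=\gamma\mu(cu^e)$ for some $\gamma\in G(\Fpbar[[u]])$. The Newton point is $u$-adically locally constant, so we may take $\gamma\in G(k[[u]])$ with $k$ finite. By the surjectivity in (S3), after enlarging $k$ there is a point $x\in S(k)$ such that, in a suitable basis, $b_x=h\mu(p)$ with $\bar h=\gamma\bmod u$. Let $K'$ have residue field $k$. Then $g\in D_{b_x,K'}$, so $\nu$ has positive probability on this double coset. Theorem \ref{Main} provides a lift of $x$ with $e\HN(\tilde x)=\nu$.
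\end{proof}

\end{document}
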